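\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\eps}{\epsilon}

\title[Potential automorphy over arbitrary number fields]{On potential automorphy over arbitrary number fields in generic weight}
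\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Potential automorphy theorems assume that the base field is CM or totally real. We show that, for a polarized Galois representation of an arbitrary number field whose Hodge--Tate numbers at the various embeddings are all distinct, this assumption follows from the other standard hypotheses. Such a representation is therefore potentially automorphic, as predicted by the conjectures of Fontaine--Mazur and Langlands. This extends to every dimension the theorem of Artin and Weil that a Hecke character of generic infinity type requires a CM field. We also rule out generic weights over fields with a complex place without assuming any self-duality. The main additional tool is the vanishing of adjoint Selmer groups, applied to induced representations.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{BL}, potential automorphy is proved for certain odd-dimensional conjugate self-dual representations of the Galois group of a CM field. The restrictions on dimension and weight were later removed in \cite{BLGGT}. Self-duality was removed in the ordinary case in \cite{Qian}, and residual hypotheses have recently been removed in some two-dimensional cases \cite{ThFM}. All these theorems assume that the base field is CM or totally real, whereas the conjectures of Fontaine--Mazur \cite{FM} and Langlands concern every number field. The aim of this paper is to remove the assumption on the field when the Hodge--Tate numbers are generic.

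We first say what a polarization means over a general field. Let $K/K_0$ be an extension of number fields of degree 1 or 2. Let $r$ be a continuous representation of $G_K$ on an $n$-dimensional $\Qbar_l$-vector space $V$, and let $\bar r$ be its semisimplified reduction. A \emph{polarization} of $r$ over $K_0$ is a non-degenerate bilinear form $B$ on $\Ind_K^{K_0}V$ such that
$$B(y,x)=sB(x,y),\qquad B(gx,gy)=\mu(g)B(x,y)\quad(g\in G_{K_0}).$$
Here $s=\pm1$, and $\mu$ is a finite order character times an integer power of the cyclotomic character $\eps_l$. If $K\ne K_0$, we require that $V$ be isotropic. The polarization is \emph{odd} if $\mu(c_v)=s$ for the complex conjugation $c_v$ at each real place $v$ of $K_0$. Nothing is required at complex places. If $K$ is CM with maximal totally real subfield $K_0$, this is conjugate self-duality with Bella\"iche--Chenevier sign $+1$, as in \cite{BL}.

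\begin{theorem}\label{main1}
Let $K/K_0$ be any quadratic extension of number fields, and let $F$ be the maximal totally real subfield of $K_0$. Let $l$ be a prime unramified in $K$, with $l\ge 2(n+1)$ and $l>[K:F]$. Suppose that
$$r:G_K\to\GL_n(\Qbar_l)$$
has the following properties.
\begin{enumerate}
\item It is unramified outside a finite set of places.
\item It has an odd polarization over $K_0$.
\item It is potentially diagonalizable at each place above $l$.
\item For each $\sigma:F\to\Qbar_l$, the $n[K:F]$ Hodge--Tate numbers of $r$ at the embeddings of $K$ extending $\sigma$ are distinct.
\item $\bar r|_{G_{K(\zeta_l)}}$ is irreducible.
\end{enumerate}
Then $K_0$ is totally real and $K$ is a CM field. Moreover, $r|_{G_{K'}}$ is automorphic for some finite CM extension $K'/K$.
\end{theorem}

Condition (3) holds if $r$ is potentially crystalline and ordinary, or crystalline in the Fontaine--Laffaille range \cite[Lemma 1.4.3]{BLGGT}. There is a parallel statement for self-dual representations. In odd dimension their middle Hodge--Tate number is determined by the multiplier, so we use a different genericity condition there. That case needs no sign hypothesis.

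\begin{theorem}\label{main2}
Let $K$ be any number field, $F$ its maximal totally real subfield, and $m=[K:F]$. Let $n\ge2$, and let $r:G_K\to\GL_n(\Qbar_l)$ satisfy (1) and (3) of Theorem \ref{main1}. Assume one of the following.
\begin{description}
\item[Case X] The prime $l$ is as in Theorem \ref{main1}, and (2), (4) and (5) hold with $K_0=K$.
\item[Case Y] The dimension $n$ is odd, $r$ takes values in $\mathrm{GO}_n$, and $l\ge2(n^m+1)$. The tensor induction of $r$ to $G_F$ has distinct Hodge--Tate numbers at each embedding of $F$, and its reduction is irreducible on $G_{F(\zeta_l)}$.
\end{description}
Then $K$ is totally real, and $r|_{G_{K'}}$ is automorphic for some finite totally real extension $K'/K$.
\end{theorem}

The Hodge--Tate numbers in Case Y are the sums $\sum_{\tau|\sigma}h_\tau$ with $h_\tau\in\HT_\tau(r)$. Our third theorem assumes no duality at all.

\begin{theorem}\label{main3}
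Let $K\subset\Qbar$ be a number field which is not totally real. Let $c\in G_\Q$ be a complex conjugation which is not the identity on $K$, and put $L=K\cdot c(K)$. Let $n\ge2$, and let $l$ be unramified in $K$, with $l\ge2(n^2+1)$ and $l>[L:\Q]$. Suppose that $r:G_K\to\GL_n(\Qbar_l)$ satisfies (1) and (3) of Theorem \ref{main1}, and that $\bar r\otimes(\bar r^c)^\vee$ is irreducible on $G_{L(\zeta_l)}$. Write $\HT_\tau(r)=\{h_{\tau,1},\dots,h_{\tau,n}\}$. Then two of the integers
$$h_{\tau,i}-h_{\tau',j}\qquad(\tau\ne\tau',\ 1\le i,j\le n)$$
with different indices are equal.
\end{theorem}

Taking for $B$ the determinant pairing in Case X gives the following.

\begin{corollary}\label{gl2}
Let $K$ be any number field, and let $l>\max(5,[K:\Q])$ be unramified in $K$. Let $r:G_K\to\GL_2(\Qbar_l)$ satisfy (1), (3) and (5) of Theorem \ref{main1}. Suppose that $\det r$ is a finite order character times a power of $\eps_l$, and is odd at every real place. If the gaps $|h_{\tau,1}-h_{\tau,2}|$ are non-zero and pairwise distinct, then $K$ is totally real and $r$ is potentially modular.
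\end{corollary}

The method also gives new information about automorphic Galois representations. Here no hypothesis is needed on $l$, on the residual representation, or on potential diagonalizability.

\begin{theorem}\label{main4}
Let $E$ be a CM field with maximal totally real subfield $E^+$. Let $\rho$ be the $l$-adic representation attached to a regular algebraic cuspidal polarized automorphic representation of $\GL_N(\A_E)$. Suppose that $\rho|_{G_{E(\zeta_{l^\infty})}}$ is irreducible.
\begin{enumerate}
\item If $\rho$ is induced from a finite extension $L/E$, then $L$ is a CM field.
\item Let $\fh\subset\ad\rho$ be the Lie algebra of the Zariski closure of the projective image of $\rho$. Then each complex conjugation in $G_{E^+}$ acts by $-1$ on some Cartan subalgebra of $\fh$.
\end{enumerate}
\end{theorem}

For $n=1$, Theorem \ref{main1} follows from the Artin--Weil description of the infinity types of algebraic Hecke characters \cite{Weil}. Patrikis \cite{Pat} has studied the expected generalization, in which Hodge--Tate numbers depend only on the restriction of the embedding to the maximal CM or totally real subfield. He deduces the automorphic analogue, in regular weight, from Clozel's work. For a single $l$-adic representation, the closest earlier result that I know is due to Calegari \cite{Cal}. Under local and residual hypotheses, he shows that a two-dimensional ordinary representation of an imaginary quadratic field has parallel weight. The idea of proving non-existence by applying potential automorphy to an auxiliary representation comes from that paper. The scarcity of geometric points over general fields was predicted by Calegari and Mazur \cite{CM}.

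The scope of these results should be kept in mind. Over a field which is neither CM nor totally real, they verify the conjecture by showing that the representations in question do not exist. They construct no new automorphic forms. They do not treat weights which repeat from one embedding to another, such as those of an elliptic curve over a complex cubic field. Nor do they prove the full descent of weights considered in \cite{Pat}.

\medskip
Here is an outline of the proof. We induce $r$ to the totally real field $F$, obtaining a self-dual representation $R$ with distinct Hodge--Tate numbers. An auxiliary twist makes $R$ residually irreducible, so it is potentially automorphic by \cite{BLGGT}. This alone does not say anything about $K$. The weights of $R$ are symmetric and its sign is correct, and since $K/F$ need not be solvable, we cannot pass to an automorphic form over $K$.

Instead we use the adjoint Bloch--Kato Selmer group of $R$, which vanishes because $R$ is potentially automorphic. The Euler characteristic formula then shows that each summand of the adjoint representation has non-negative Taylor--Wiles defect. The defects add up to zero; this is the `numerical coincidence' of \cite{CHT}. So \emph{every summand} has defect zero. Since $R$ is induced, its adjoint has a summand whose defect detects the archimedean places of $K$, and the theorems follow. In Theorem \ref{main1}, the dual Selmer group of this summand is spanned by the relative units of $K/K_0$, which are also the obstruction in the Artin--Weil theorem.

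\medskip
Section \ref{sec-defect} introduces the defect and computes it. Section \ref{sec-review} states the automorphy and vanishing theorems that we use, and deduces the statement about summands. Section \ref{sec-proofs} proves the main theorems. Two facts about characters are left to Appendix \ref{app}.

\section{Extending the Taylor--Wiles count to arbitrary fields}\label{sec-defect}

CM fields are totally imaginary. A representation is \emph{geometric} if it is finitely ramified and de Rham above $l$. It is \emph{regular} if its Hodge--Tate numbers at each embedding are distinct. We normalize $\HT_\tau(\eps_l)=\{-1\}$, and write $r_1(K)$ and $r_2(K)$ for the numbers of real and complex places of $K$.

\begin{definition}
The \emph{defect} of a geometric representation $W$ of $G_K$ is
$$\delta_K(W)=\sum_{v|\infty}\dim W^{G_{K_v}}-\sum_{\tau:K\to\Qbar_l}\#\{h\in\HT_\tau(W):h<0\},$$
where Hodge--Tate numbers are counted with multiplicity.
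\end{definition}

Poitou--Tate duality gives the Euler characteristic formula for Bloch--Kato Selmer groups \cite[II.2.2]{FPR}. Writing $h^i$ for $\dim H^i$, it reads
\begin{equation}\label{euler}
h^1_f(K,W^\vee(1))-h^1_f(K,W)=\delta_K(W)+h^0(K,W^\vee(1))-h^0(K,W).
\end{equation}

\begin{lemma}\label{formal}
The defect is additive in direct sums, and has the following properties.
\begin{enumerate}
\item If $F\subset K$, then $\delta_F(\Ind_K^FW)=\delta_K(W)$.
\item If every archimedean place splits completely in $K'/K$, then $\delta_{K'}(W)=[K':K]\,\delta_K(W)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), Mackey's formula gives $(\Ind W)^{G_{F_v}}\cong\bigoplus_{w|v}W^{G_{K_w}}$, and $\HT_\sigma(\Ind W)$ is the union of the multisets $\HT_\tau(W)$ for $\tau|\sigma$. For (2), each term in the definition is repeated $[K':K]$ times.
\end{proof}

\begin{lemma}\label{lie}
Let $\fh$ be a reductive Lie algebra over $\Qbar_l$, with a geometric action of $G_K$ by automorphisms. Suppose that $\fh$ has exactly $u=(\dim\fh-\rk\fh)/2$ negative Hodge--Tate numbers at every embedding. Then
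$$\delta_K(\fh)\ge r_2(K)\rk\fh.$$
Equality holds if and only if, for each real place $v$, the element $c_v$ acts by $-1$ on some Cartan subalgebra.
\end{lemma}
\begin{proof}
Let $\fh=\mathfrak k\oplus\mathfrak p$ be the decomposition into the $+1$ and $-1$ eigenspaces of $c_v$. Let $\mathfrak a\subset\mathfrak p$ be a maximal abelian subspace of semisimple elements, and let $\mathfrak m$ be its centralizer in $\mathfrak k$. Then $\dim\mathfrak k-\dim\mathfrak p=\dim\mathfrak m-\dim\mathfrak a$ (see \cite{KR}). Hence
$$2\dim\mathfrak k=\dim\fh+\dim\mathfrak m-\dim\mathfrak a\ge2u,$$
with equality exactly when $\mathfrak a$ is a Cartan subalgebra. Each complex place contributes $\dim\fh=2u+\rk\fh$ to the first sum in the defect. The second sum is $(r_1(K)+2r_2(K))u$.
\end{proof}

For a representation $r$ on $V$ polarized over $K_0$, let $\fg(r)$ be the Lie algebra of endomorphisms of $\Ind_K^{K_0}V$ which are skew for $B$ and preserve each translate of $V$. The group $G_{K_0}$ acts on it by conjugation. Lemma \ref{lie} applies in each of the following cases.

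\begin{itemize}
\item[(a)] $K=K_0$, $r$ is regular, and $\fh=\fg(r)$. This is $\mathfrak{sp}_n$ or $\mathfrak{so}_n$, of rank $\lfloor n/2\rfloor$. As a representation it is $\mathrm{Sym}^2r\otimes\mu^{-1}$ or $\wedge^2r\otimes\mu^{-1}$. Its Hodge--Tate numbers are therefore symmetric about $0$, and $0$ occurs $\lfloor n/2\rfloor$ times.
\item[(b)] $K\ne K_0$, and $\fh=\fz$ is the line in $\fg(r)$ spanned by the element acting as $1$ on $V$ and $-1$ on its other translate. The group $G_{K_0}$ acts on $\fz$ by the quadratic character of $K/K_0$, and $u=0$. Thus $\delta_{K_0}(\fz)=0$ if and only if $K_0$ is totally real and $K$ is totally imaginary.
\item[(c)] $r$ is any regular representation of $G_K$, and $\fh=\ad^0r$, of rank $n-1$.
\end{itemize}

\section{Review of certain potential automorphy and vanishing theorems}\label{sec-review}

Let $E$ be a CM field, and let $\rho:G_E\to\GL_N(\Qbar_l)$. Following \cite[\S2.1]{BLGGT}, we call $\rho$ \emph{totally odd polarized} if it is equipped with a character $\mu$ of $G_{E^+}$ such that, for each complex conjugation $c\in G_{E^+}$, there is a non-degenerate symmetric pairing satisfying
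$$\langle\rho(g)x,\rho(cgc)y\rangle_c=\mu(g)\langle x,y\rangle_c\qquad(g\in G_E).$$
Only $\mu|_{G_E}$ appears here, so we may multiply $\mu$ by the quadratic character of $E/E^+$ to match the normalization of \cite{BLGGT}. For irreducible $\rho$, the action of $G_E$ on $\ad\rho=\End(\rho)$ extends to $G_{E^+}$, with each $c$ acting by $X\mapsto-X^*$. Here $X^*$ is the adjoint for $\langle\,,\rangle_c$.

The representation attached to a regular algebraic cuspidal polarized automorphic representation is geometric, regular and totally odd polarized. See \cite[Theorem 2.1.1]{BLGGT}; the assertion about the sign is due to \cite{BC}. We call such a polarized representation \emph{automorphic}.

Potential diagonalizability is defined in \cite[\S1.4]{BLGGT}. It implies potential crystallinity, and can be checked after a finite extension. It is preserved by direct sums, duals, tensor products and twists by potentially crystalline characters \cite[\S\S1.3--1.4]{BLGGT}. It is therefore preserved by induction and tensor induction.

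\begin{theorem}[Barnet-Lamb, Gee, Geraghty, Taylor; Theorem 4.5.1 and Corollary 4.5.2 of \cite{BLGGT}]\label{PA}
Let $E$ be CM or totally real. Let $\rho:G_E\to\GL_N(\Qbar_l)$ be geometric, regular and potentially diagonalizable above $l$, with $\bar\rho|_{G_{E(\zeta_l)}}$ irreducible.
\begin{enumerate}
\item Suppose that $E$ is CM, $\zeta_l\notin E$, and $\rho$ is totally odd polarized. Let $d$ be the largest dimension of an irreducible constituent of the restriction of $\bar\rho$ to the closed subgroup generated by all Sylow pro-$l$ subgroups. Suppose that $l\ge2(d+1)$. Then the polarized representation $\rho$ becomes automorphic over a finite CM extension of $E$, which can be chosen linearly disjoint from any given finite extension.
\item Suppose that $E$ is totally real and $l\ge2(N+1)$. Suppose that $\rho$ is symplectic with totally odd multiplier, or orthogonal with totally even multiplier. Then $\rho$ becomes automorphic over a finite totally real extension of $E$.
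\end{enumerate}
\end{theorem}

\begin{theorem}[Thorne; the main theorem of \cite{ThSel}]\label{SV}
Let $E$ be CM, and let $\rho$ be an automorphic polarized representation of $G_E$. If $\rho|_{G_{E(\zeta_{l^\infty})}}$ is irreducible, then $H^1_f(E^+,\ad\rho)=0$.
\end{theorem}

Earlier versions, with stronger conditions on the image, are due to Allen \cite{Allen} and Newton--Thorne \cite{NT}. Allen combines the vanishing with duality to prove that deformation rings are smooth at automorphic points. We apply duality to each summand separately.

\begin{proposition}\label{balance}
Under the hypotheses of Theorem \ref{SV}, every $G_{E^+}$-stable subspace $W\subset\ad\rho$ has $\delta_{E^+}(W)=0$.
\end{proposition}
\begin{proof}
Since $\rho$ is irreducible and the coefficients have characteristic zero, $\ad\rho$ is semisimple. Write $\ad\rho=W\oplus W'$.

The $G_E$-invariants of $\ad\rho$ are the scalars, on which $c$ acts by $-1$. So $h^0(E^+,W)=0$. A non-zero invariant in $(\ad\rho)^\vee(1)$ would give $\rho\cong\rho\otimes\eps_l$, which is impossible on taking determinants. So $h^0(E^+,W^\vee(1))=0$. Theorem \ref{SV} gives $h^1_f(E^+,W)=0$. Thus (\ref{euler}) becomes
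$$\delta_{E^+}(W)=h^1_f(E^+,W^\vee(1))\ge0.$$
The same holds for $W'$.

By regularity, $\ad\rho$ has $N(N-1)/2$ negative Hodge--Tate numbers at each embedding. The invariants of a complex conjugation are the endomorphisms which are skew for a symmetric form, and these also have dimension $N(N-1)/2$. Hence $\delta_{E^+}(W)+\delta_{E^+}(W')=0$, and both terms vanish.
\end{proof}

\begin{corollary}\label{selfdual}
Let $F$ be totally real. Let $R:G_F\to\GL_N(\Qbar_l)$ be geometric, regular and potentially diagonalizable above $l$, with an odd polarization over $F$. Suppose that $\bar R|_{G_{F(\zeta_l)}}$ is irreducible, that $l\nmid N$, and that $l\ge2(d+1)$, with $d$ defined for $\bar R$ as in Theorem \ref{PA}. Then every $G_F$-stable subspace of $\fg(R)$ has defect zero.
\end{corollary}
\begin{proof}
Let $M$ be the extension of $F$ cut out by $\bar R$ and $\zeta_l$. Choose a CM quadratic extension $E/F$ linearly disjoint from $M$. Then $\zeta_l\notin E$, and $\bar R|_{G_{E(\zeta_l)}}$ is irreducible.

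For a complex conjugation $c$, put $\langle x,y\rangle_c=B(x,R(c)y)$. Oddness gives
$$\langle y,x\rangle_c=\mu(c)B(R(c)y,x)=\mu(c)s\,\langle x,y\rangle_c=\langle x,y\rangle_c.$$
These pairings make $R|_{G_E}$ totally odd polarized. By Theorem \ref{PA}(1), it becomes automorphic over a CM extension $E'/E$ linearly disjoint from $ME$. In particular $R$ is irreducible on $G=G_{E'(\zeta_l)}$.

We claim that $R$ is also irreducible on $H=G_{E'(\zeta_{l^\infty})}$. The group $G/H\cong\Z_l$ permutes the isotypic components of $R|_H$ transitively. Their number is a power of $l$ dividing $N$, so it is $1$. Thus $A=\End_H(R)$ is a matrix algebra. A topological generator of $G/H$ acts on $A$ as conjugation by some $a\in A^\times$. The centralizer of $a$ in $A$ is $\End_G(R)=\Qbar_l$. Hence $a$ is scalar and $A=\Qbar_l$, proving the claim.

So Proposition \ref{balance} applies to $R|_{G_{E'}}$. For $X\in\fg(R)$ we have $-X^*=R(c)XR(c)^{-1}$. The inclusion $\fg(R)\subset\ad(R|_{G_{E'}})$ is therefore equivariant for $G_{F'}$, where $F'=(E')^+$. It follows that each $G_F$-stable $W\subset\fg(R)$ has $\delta_{F'}(W)=0$. By Lemma \ref{formal}(2), $\delta_F(W)=0$.
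\end{proof}

\section{Arguments for the main theorems}\label{sec-proofs}

Theorems \ref{main1} and \ref{main3}, and Case X of Theorem \ref{main2}, will follow from a single statement.

\begin{theorem}\label{restated}
Let $K/K_0$ have degree 1 or 2, and let $F$ be any totally real subfield of $K_0$. Let $l$ be unramified in $K$, with $l\ge2(n+1)$ and $l>[K:F]$. Let $r:G_K\to\GL_n(\Qbar_l)$ satisfy (1)--(5) of Theorem \ref{main1}. Then every $G_{K_0}$-stable subspace $W\subset\fg(r)$ has $\delta_{K_0}(W)=0$.
\end{theorem}

\begin{proof}
Note that $l\ge5$. The assumption that $l$ is unramified will be used only through its consequence
\begin{equation}\label{disjoint}
[K(\zeta_l):K]=l-1.
\end{equation}

\emph{Step A: extending the multiplier.} Write $\mu=\chi\eps_l^{-w}$, with $\chi$ of finite order. Let $\chi_0$ be either the trivial character of $G_\Q$ or the quadratic character of $\Q(i)$, chosen so that $\chi_0(c)(-1)^w=s$. By oddness, $\chi\chi_0$ is trivial on complex conjugation at each real place of $K_0$.

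By Lemma \ref{sqrt}, there is a totally real field $F_1$ such that $\chi\chi_0=\xi^2$ on $G_{K_0F_1}$, with $\xi$ of finite order. We take $F_1$ linearly disjoint over $\Q$ from the Galois closure of the extension of $K$ cut out by $\bar r$ and $\zeta_l$. Replace $F$, $K_0$ and $K$ by their composita with $F_1$, and replace $r$ by $r\otimes\xi^{-1}$. This preserves (1)--(5), (\ref{disjoint}) and the degree $[K:F]$. By Lemma \ref{formal}(2), it multiplies $\delta_{K_0}(W)$ by $[F_1:\Q]$.

We may therefore assume that $\mu=\chi_0\eps_l^{-w}$. This is a character of $G_F$ taking the value $s$ on every complex conjugation.

\smallskip\emph{Step B: an auxiliary twist.} Let $M$ be the Galois closure over $\Q$ of the extension of $K$ cut out by $\bar r$ and $\zeta_{3l}$. Choose a prime $q\nmid6l$ which splits completely in $M$. Choose a place of $\Qbar$ above $q$, with inertia group $I\subset G_M$, and let $\fQ$ be the place of $K$ below it. By Lemma \ref{GW}, there is a character $\theta$ of $G_K$ which is ramified at $\fQ$ and unramified at the other places above $q$. We take $\theta$ of order $2$ if $K=K_0$, and of order $3$ otherwise.

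If $K=K_0$, put $\psi=\theta$. Twisting by $\psi$ changes neither the polarization nor $\fg(r)$.

If $K\ne K_0$, choose $\gamma\in G_{K_0}\setminus G_K$, and put $\psi(g)=\theta(g)/\theta(\gamma^{-1}g\gamma)$. Then
$$\psi(\gamma^{-1}g\gamma)=\psi(g)^{-1},\qquad\psi(\gamma^2)=1.$$
So $\Ind_K^{K_0}(r\otimes\psi)$ can be realized on the original space $V\oplus\gamma V$. The action of $\gamma$ is unchanged, and that of $g\in G_K$ is multiplied by $\mathrm{diag}(\psi(g),\psi(g)^{-1})$. These diagonal elements preserve $B$ and commute with $\fg(r)$. Again the twist changes neither the polarization nor the $G_{K_0}$-module $\fg(r)$.

Now put
$$R=\Ind_K^F(r\otimes\psi)=\bigoplus_{g\in G_F/G_K}gV,\qquad N=n[K:F].$$
We call the subspaces $gV$, and their reductions $g\bar V$, the \emph{blocks}.

\smallskip\emph{Step C: residual irreducibility.} Choose $\iota\in I$ with $\zeta=\theta(\iota)\ne1$. Since $\iota\in G_M$, it acts on the block $g\bar V$ by the scalar $\bar\psi(g^{-1}\iota g)$. Since $q$ splits completely in $M$, we have $\theta(g^{-1}\iota g)=1$ for all $g\in G_F\setminus G_K$. Thus $\iota$ acts by $\zeta$ on $\bar V$, by $\zeta^{-1}$ on $\gamma\bar V$ if $K\ne K_0$, and trivially on every other block. As $l\ge5$, the block $\bar V$ is exactly the $\zeta$-eigenspace. The projector onto $\bar V$ is therefore a polynomial in $\bar R(\iota)$.

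We have $\iota\in G_{F(\zeta_l)}$, and by (\ref{disjoint}) this group permutes the blocks transitively. So a non-zero $G_{F(\zeta_l)}$-stable subspace $U$ is preserved by all the block projectors, and $U\cap\bar V\ne0$. This intersection is stable under $G_{K(\zeta_l)}$, so it equals $\bar V$ by (5). Hence $U$ contains every block, and $\bar R|_{G_{F(\zeta_l)}}$ is irreducible.

\smallskip\emph{Step D: applying Corollary \ref{selfdual}.} We check its remaining hypotheses.
\begin{enumerate}
\item \emph{$R$ is geometric and potentially diagonalizable.} This follows from (1) and (3), as $\psi$ has finite order.
\item \emph{$R$ is regular.} This is (4).
\item \emph{$R$ has an odd polarization over $F$.} Let $\tilde V=\Ind_K^{K_0}(r\otimes\psi)$. Declare the distinct translates of $\tilde V$ to be orthogonal, and set $B(gx,gy)=\mu(g)B(x,y)$ for $g\in G_F$ and $x,y\in\tilde V$. By Step A this is well defined, has sign $s$ and multiplier $\mu$, and is odd.
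\item \emph{$l$ is large enough.} Since $l>n$ and $l>[K:F]$, we have $l\nmid N$. Since $l$ exceeds the number of blocks, every pro-$l$ subgroup of $G_F$ preserves each block. So $d\le n$, and $l\ge2(d+1)$.
\end{enumerate}
The block diagonal skew endomorphisms of $R$ form a subspace of $\fg(R)$ isomorphic to $\Ind_{K_0}^F\fg(r)$. It contains $\Ind_{K_0}^FW$. Corollary \ref{selfdual} and Lemma \ref{formal}(1) now give
$$\delta_{K_0}(W)=\delta_F(\Ind_{K_0}^FW)=0.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Apply Theorem \ref{restated} to the line $\fz$ of example (b) in Section \ref{sec-defect}. We find that $K_0$ is totally real and $K$ is totally imaginary. The pairings $\langle x,y\rangle_c=B(x,cy)$ on $V$ are non-degenerate, and they are symmetric by the computation in Corollary \ref{selfdual}. So $r$ is totally odd polarized. It is regular by (4), and $\zeta_l\notin K$. Theorem \ref{PA}(1) completes the proof.
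\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We first show that $\delta_K(\fg(r))=0$. In Case X this is Theorem \ref{restated}.

In Case Y, let $\mu$ be the multiplier of $r$. Since $(\det r)^2=\mu^n$, the potentially crystalline character $\lambda=\det r\cdot\mu^{-(n-1)/2}$ satisfies $\lambda^2=\mu$. In particular $\mu$ is even at all real places. Twisting by $\lambda^{-1}$ preserves the hypotheses, so we may suppose that $r$ takes values in $\mathrm O(V)$.

The tensor induction $T$ of $r$ is then obtained from a homomorphism $G_F\to\mathrm O(V)^m\rtimes S_m$ and the natural action on $V^{\otimes m}$. It preserves the product form, which is symmetric. So it has an odd polarization, with $s=1$ and trivial multiplier. Corollary \ref{selfdual} applies to $T$, since $d\le n^m<l$. The Lie algebra of $\mathrm O(V)^m$ acts faithfully on $V^{\otimes m}$, giving an equivariant inclusion $\Ind_K^F\fg(r)\subset\fg(T)$. Hence $\delta_K(\fg(r))=0$ in this case too.

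In both cases, Lemma \ref{lie} and example (a) give
$$0=\delta_K(\fg(r))\ge r_2(K)\lfloor n/2\rfloor.$$
So $K$ is totally real, that is, $K=F$. The hypotheses are now those of Theorem \ref{PA}(2), which gives potential automorphy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Suppose that the differences are all distinct. The element $c$ acts non-trivially on $L$; let $L_0$ be its fixed field. Let $G_L$ act on $U=V\otimes V^\vee$ by
$$\rho(g)=r(g)\otimes r^\vee(cgc).$$
The symmetric pairing $\langle x\otimes\phi,y\otimes\phi'\rangle=\phi'(x)\phi(y)$ satisfies $\langle\rho(g)u,\rho(cgc)u'\rangle=\langle u,u'\rangle$. Define a form on $U\oplus cU$ by making both summands isotropic and setting
$$B(u,cu')=B(cu',u)=\langle u,u'\rangle.$$
This form is symmetric and $G_{L_0}$-invariant, so it is an odd polarization of $\rho$ over $L_0$.

An embedding $\eta$ of $L$ is determined by the two embeddings $\tau=\eta|_K$ and $\tau'=(\eta\circ c)|_K$, and these are different. The Hodge--Tate numbers of $\rho$ at $\eta$ are the $h_{\tau,i}-h_{\tau',j}$. So $\rho$ satisfies (4) with $F=\Q$. The other hypotheses of Theorem \ref{restated} for $\rho$ and $L/L_0$ follow from our assumptions.

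Restriction to $U$ identifies $\fg(\rho)$ with $\End(U)$, on which $c$ acts as minus the adjoint. Thus $c$ sends $X\otimes1$ to $-1\otimes{}^tX$. It follows that
$$W=(\mathfrak{sl}(V)\otimes1)\oplus(1\otimes\mathfrak{sl}(V^\vee))$$
is $G_{L_0}$-stable and isomorphic to $\Ind_L^{L_0}(\ad^0r|_{G_L})$. Theorem \ref{restated} gives $\delta_{L_0}(W)=0$. But Lemmas \ref{formal} and \ref{lie} give
$$\delta_{L_0}(W)=\delta_L(\ad^0r)\ge(n-1)\,r_2(L)>0,$$
since $r$ is regular and $L$ is not totally real. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
(1) Choose an open normal subgroup $H$ of $G_{E^+}$, contained in $G_E$ and in $G_L$. Since $\rho$ is regular, $\rho|_H$ is a sum of pairwise non-isomorphic irreducible representations. Their projectors $e_1,\dots,e_k$ form a basis of $Z=(\ad\rho)^H$. The group $G_{E^+}$ acts on $Z$ through a finite quotient, so all Hodge--Tate numbers of $Z$ are zero. By Proposition \ref{balance}, no complex conjugation has a non-zero fixed vector in $Z$.

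The group $G_E$ permutes the $e_i$. A complex conjugation $c$ sends $e_i$ to $-e_i^*$, where $e_i^*$ is again one of the projectors. So $G_{E^+}$ permutes the lines $\Qbar_le_i$. The vector $e_i-e_i^*$ is fixed by $c$, hence is zero. Therefore the stabilizer of each line contains every complex conjugation, and its fixed field $L_i$ is totally real. The stabilizer of $e_i$ in $G_E$ is $G_{L_iE}$.

Write $\rho=\bigoplus_{g\in G_E/G_L}gV'$, where $V'$ is the inducing subspace. Since $V'$ is $H$-stable, it contains the image of some $e_i$. An element of $G_E$ fixing $e_i$ must preserve $V'$, and so lies in $G_L$. Thus $E\subset L\subset L_iE$. A totally imaginary subfield of a CM field is CM, which proves (1).

(2) View $\fh$ as a reductive subalgebra of $\mathfrak{sl}_N$. It is stable under $G_{E^+}$, because $\rho(cgc)=\mu(g)(\rho(g)^*)^{-1}$. After extension of scalars, each Hodge--Tate cocharacter of $\rho$ factors through the Zariski closure of $\rho(G_E)$. Its $N$ weights are distinct, so its centralizer in $\fh$ is abelian, and is therefore a Cartan subalgebra. Hence $\fh$ has $(\dim\fh-\rk\fh)/2$ negative Hodge--Tate numbers at each embedding. Proposition \ref{balance} gives $\delta_{E^+}(\fh)=0$, and the result is the case of equality in Lemma \ref{lie}.
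\end{proof}

\appendix
\section{Some simple class field theory}\label{app}

\begin{lemma}\label{sqrt}
Let $K$ be a number field, and let $\chi$ be a finite order character of $G_K$ which is trivial on complex conjugation at each real place. Let $M/\Q$ be a finite Galois extension. There is a totally real field $F_1$, linearly disjoint from $M$ over $\Q$, such that $\chi|_{G_{KF_1}}$ is the square of a finite order character.
\end{lemma}
\begin{proof}
The obstruction to a square root is the image $\beta$ of $\chi$ under the connecting map
$$H^1(G_K,\Q/\Z)\to H^2(G_K,\Z/2\Z)=\mathrm{Br}(K)[2].$$
By hypothesis, $\beta$ is trivial at the archimedean places. Let $S$ be the finite set of rational primes below the places where it is non-trivial.

Choose $k$ with $2^k>[K:\Q]$. By weak approximation there is a monic polynomial over $\Q$ of degree $2^k$, with all roots real, which is Eisenstein at each prime of $S$ and at one further prime unramified in $M$. Let $F_1$ be generated by a root. The further prime is totally ramified in $F_1$, so $F_1\cap M=\Q$.

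Let $w$ be a place of $KF_1$ above a place $v$ of $K$, with $v|p$ and $p\in S$. The degree of $(KF_1)_w$ over $\Q_p$ is divisible by $2^k$, while that of $K_v$ is not. So $[(KF_1)_w:K_v]$ is even. All local invariants of $\beta$ therefore vanish over $KF_1$, and $\beta$ becomes trivial there.
\end{proof}

\begin{lemma}\label{GW}
Let $q\equiv1\pmod 6$ be a prime which splits completely in $K$, let $\fQ|q$, and let $e\in\{2,3\}$. There is a character of $G_K$ of order $e$ which is ramified at $\fQ$ and unramified at the other places above $q$.
\end{lemma}
\begin{proof}
The group $G_{K_\fQ}=G_{\Q_q}$ has a ramified character of order $e$, since $e|q-1$. Prescribe this character at $\fQ$, and the trivial character at the other places above $q$. The Grunwald--Wang theorem \cite[Chapter IX, \S2]{NSW}, which has no exceptional case for prime exponent, gives a global character of order $e$ with these local components.
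\end{proof}

\end{document}
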